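\documentclass{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}

\begin{document}

\title{Unknotting numbers of genus one knots and their cables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the positive $4$-dimensional clasp number for a family of cables of double twist knots. It grows quadratically with the cabling parameter. As a special case, every positive integer is both the unknotting number and the $4$-dimensional clasp number of some two-bridge knot of genus one.
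\end{abstract}

\section{Introduction}

The \emph{$4$-dimensional clasp number} $c(K)$ of a knot $K\subset S^3$ is the least number of double points of a smooth, generically immersed disk in $B^4$ bounded by $K$. Counting only the positive double points gives the \emph{positive clasp number} $c^+(K)$. Both $c^+(K)$ and the $4$-ball genus $g_4(K)$ are at most $c(K)$, which is at most the unknotting number $u(K)$. A basic question is whether $u$, or at least $c$, is bounded above by a function of the genus. To our knowledge this has been open even for knots of Seifert genus one. We answer it in the negative.

For $m,n\geq 1$, let $D_{m,n}$ be the positive double twist knot. It bounds a plumbing of two unknotted bands with $m$ and $n$ full twists, and has Seifert matrix $\left(\begin{smallmatrix}-m&1\\0&-n\end{smallmatrix}\right)$. Thus $D_{1,1}$ is the right-handed trefoil and $D_{2,2}$ is $7_4$. We write $K_{p,q}$ for the cable of $K$ that winds $p$ times longitudinally.

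\begin{thm}\label{main}
Let $K=D_{m,n}$, and let $p\geq1$ and $q$ be coprime with $|q|\leq 2pm+1$. Then
$$c^+(K_{p,q})=p^2m$$
whenever $n\geq 16(p^2m)^4$. If moreover $q=2pm\pm1$, then $u(K_{p,q})=c(K_{p,q})=p^2m$.
\end{thm}

\noindent
The case $p=1$ settles the question above. The proof also determines the order of growth for all $m$ and $n$.

\begin{cor}\label{genusone}
The genus one knots $D_{m,n}$ satisfy
$$u(D_{m,n})=c(D_{m,n})=m$$
for $n\geq 16m^4$. For all $n\geq m$, they satisfy $m/32<c(D_{m,n})\leq u(D_{m,n})\leq m$.
\end{cor}

\noindent
For an example with $p>1$, let $K$ be the twist knot $D_{1,n}$ with $n\geq 16p^8$. Then $u(K)=1$ and $K_{p,1}$ has genus $p$, but $u(K_{p,1})\geq p^2$. Proposition \ref{general} extends this quadratic lower bound to every satellite pattern.

Kronheimer and Mrowka \cite{KMconc} asked whether $c^+-g_4$ can be arbitrarily large. Daemi and Scaduto \cite{DS} showed that it can, using connected sums of double twist knots, but their lower bound for these knots stays below $2g_4$. The difference $c-g_4$ was also shown to be unbounded in \cite{JZ} and \cite{FP}, again by families whose $4$-ball genus tends to infinity. The largest unknotting number that we know to have been established in genus one is $u(9_{35})=3$ \cite{Owens}. For cables of a nontrivial knot, Hom, Lidman and Park \cite{HLP} proved the linear bound $u(K_{p,q})\geq p$. See \cite{CZZ} and \cite{IPT} for recent work on unknotting numbers through satellite formulas and singular instantons.

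Our cabling step parallels the proof of Wu's cabling formula for $\nu^+$ \cite{Wu}. Wu compares a cable with its companion through the reducible surgery (\ref{redeq}), by following the dual knot into the two summands. This gives the exact $4$-ball genus of many cables when the bound is sharp for the companion. Since $\nu^+\leq g_4$, that invariant cannot answer our question. We make a similar comparison with flat connections in place of ${\rm Spin}^c$ structures, and with Chern--Simons invariants in place of correction terms. The factor $p$ in Wu's formula then becomes $p^2$.

The obstruction itself is a moduli space argument of the kind introduced by Fintushel--Stern \cite{FS} and Furuta \cite{Furuta}, applied to the singular instantons of \cite{KM}. The idea of bounding $c^+$ by the energy of such instantons is due to Daemi and Scaduto \cite{DS}, who work with traceless meridional holonomy. Other holonomies are studied in \cite{CS,Ech,Imori}. The new point is to let the holonomy tend to the identity. At angle $2\pi/N$, a positive double point costs energy only $4/N^2$, while the flat connections on $D_{m,n}$ demand almost $4m/N^2$ for suitable $N$.

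Section 2 sets up the obstruction. In Section 3 the reducible surgery reduces flat connections on the cable to flat connections on the companion. Their Chern--Simons invariants are computed in Section 4, and Section 5 puts these ingredients together.

\section{The clasp number and the Chern--Simons invariant}

Call $K$ \emph{$r$-slice} if it bounds a smoothly embedded disk $D$ with $[D]^2=-r$ in a connected sum of $B^4$ with copies of $\CPbar$. Write $K\succeq K'$ if a smoothly embedded null-homologous annulus joins $\{0\}\times K$ to $\{1\}\times K'$ in a connected sum of $[0,1]\times S^3$ with copies of $\CPbar$. Let $\sigma_K(\omega)$ be the Levine--Tristram signature, normalized so that the right-handed trefoil has $\sigma(-1)=-2$. We use the following familiar facts.

\begin{itemize}
\item[(a)] $K$ is $4c^+(K)$-slice. Indeed, blowing up a positive double point adds twice an exceptional class to the disk, and blowing up a negative one adds zero.
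\item[(b)] If $K'$ is obtained from $K$ by changing a positive crossing to a negative one, then $K\succeq K'$ and $c^+(K')\leq c^+(K)\leq c^+(K')+1$.
\item[(c)] If $K\succeq K'$ and $K$ is $r$-slice, then $K'$ is $r$-slice. Also, $K\succeq K'$ implies $P(K)\succeq P(K')$ for every pattern $P$, because a null-homologous annulus matches the Seifert framings at its ends.
\item[(d)] If $P$ has winding number $p$ and $U$ is the unknot, then $\Delta_{P(K)}(t)=\Delta_{P(U)}(t)\Delta_K(t^p)$ and $\sigma_{P(K)}(\omega)=\sigma_{P(U)}(\omega)+\sigma_K(\omega^p)$ \cite{Lith}.
\end{itemize}

We identify $SU(2)$ with the unit quaternions. The \emph{angle} $\angle g\in[0,\pi]$ of $g\in SU(2)$ is defined by $\mathrm{Re}\,g=\cos\angle g$. It is invariant under conjugation and inversion, and $\angle(gh)\leq\angle g+\angle h$.

Fix an integer $N>4$. We regard a knot in a $3$-manifold, or an oriented surface in a $4$-manifold, as the singular set of an orbifold with isotropy $\Z/N$. In all our orbifold $SU(2)$-bundles, the generator of the isotropy acts with eigenvalues $e^{\pm2\pi i/N}$. Flat connections over $(S^3,K)$, up to gauge, then form the set $R_N(K)$ of conjugacy classes of $SU(2)$ representations of the knot group whose meridian has angle $2\pi/N$. Exactly one of these is abelian, and we call it $\Theta$. A basic example of a bundle is $L\oplus L^{-1}$, where $L$ is the orbifold line bundle associated with the singular surface, so that $L^N$ is Poincar\'e dual to that surface.

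For a connection $A$ over a $4$-orbifold, put $\kappa(A)=\frac1{8\pi^2}\int\mathrm{tr}(F_A\wedge F_A)$. When $A$ is anti-self-dual (ASD), the integrand is nonnegative and $\kappa(A)$ is called the energy. We quote three standard facts, with $\omega=e^{4\pi i/N}$.

\begin{itemize}
\item[(A1)] \cite{KM} Over a closed pair $(Z,\Sigma)$, with $\Sigma$ connected of genus $g$, a bundle has an instanton number $k\in\Z$ and a monopole number $l\in\Z$. Both vanish for $L\oplus L^{-1}$. We have
$$\kappa=k+\frac{2l}{N}-\frac{\Sigma\cdot\Sigma}{N^2},$$
and the ASD operator $d_A^*\oplus d_A^+$ has index $8k+4l-3(1-b_1+b^+)-(2g-2)$.

\item[(A2)] A sequence of ASD connections whose energies are bounded by a constant less than $1/N$ has a subsequence that converges smoothly on compact sets, up to gauge. This is Uhlenbeck's theorem in local orbifold charts (cf.\ \cite{FS}), where a bubble would carry energy at least $1/N$.

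\item[(A3)] Suppose the orbifold has a cylindrical end over $(S^3,K)$ and $\Delta_K(\omega)\neq0$. Then $\Theta$ is isolated and nondegenerate. The ASD equation for connections asymptotic to $\Theta$ is Fredholm in weighted Sobolev spaces and has the usual Kuranishi models. A sequence of solutions that converges on compact sets without loss of energy converges in the moduli space. See \cite[Chapters 3--5]{Don}, and \cite{CS,Imori} for the orbifold setting.
\end{itemize}

For a connection $B$ over $(S^3,K)$, define
$$\cs(B)=\kappa(A)\in\R\big/\tfrac1N\Z,$$
where $A$ is any connection over $[0,1]\times(S^3,K)$ that runs from $B$ to $\Theta$. This is well defined and gauge invariant, by (A1) for $S^1\times(S^3,K)$. It is constant along paths of flat connections. The representations form a compact real algebraic set, so $\cs$ takes finitely many values on $R_N(K)$.

The next proposition is our obstruction. Its chain of inequalities plays the role of the monotonicity of the filtered Floer invariants in \cite{Daemi,NST,DS}.

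\begin{prop}\label{chain}
Let $K_s\succeq\dots\succeq K_1\succeq K_0$, where $K_s$ is $r$-slice and $r<N$. Suppose that $\Delta_{K_0}(\omega)\ne0$ and $\sigma_{K_0}(\omega)=-2$. Then there are $\rho_i\in R_N(K_i)$ and real numbers $e_i\equiv\cs(\rho_i)\pmod{1/N}$ such that
$$0<e_0\leq e_1\leq\dots\leq e_s\leq \frac{r}{N^2}.$$
\end{prop}

\begin{proof}
Stack the disk and the annuli. This gives a disk $D$ for $K_0$ in a blown-up ball, with $[D]^2=-r$. Choose an orbifold metric that is a product near each $(S^3,K_i)$. Insert a neck of length $T$ along $(S^3,K_i)$ for each $i\geq1$, and attach a cylindrical end along $(S^3,K_0)$. Call the result $X_T$.

\emph{Step 1: the reducible connection.} We have $c_1(L)=d/N$, where $d$ is dual to $[D]$. Since $b_1=b^+=0$, the bundle $L$ has a finite energy ASD connection, unique up to gauge. The induced connection $A_0$ on $L\oplus L^{-1}$ is asymptotic to $\Theta$ and has energy
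$$\kappa_0=-c_1(L)^2=r/N^2<1/N.$$
Let $\mathcal M$ be the moduli space of ASD connections in the configuration space of $A_0$. They all have energy $\kappa_0$.

A reducible point of $\mathcal M$ has a line summand with the same isotropy as $L$. Its Chern class is $e+d/N$ for an integral class $e$. In the norm $\|x\|^2=-x\cdot x$, equality of energies says that $\|e+d/N\|=\|d/N\|$. Hence $\|e\|\leq2\sqrt r/N<1$, and $e=0$. So $A_0$ is the only reducible point.

\emph{Step 2: the index.} At $A_0$ the ASD operator splits along the adjoint bundle $\R\oplus L^2$. The real part has index $-1$, which comes from the stabilizer $U(1)$. We claim that the $L^2$ part has complex index $1$.

Push a genus $g$ Seifert surface $F$ of $K_0$ into $B^4$. Over $(B^4,F)$ the bundle $L^2$ is flat. Its cohomology is the $\omega$-eigenspace in the cohomology of the $N$-fold cyclic branched cover, which has Euler characteristic $2g$ and signature $\sigma_{K_0}(\omega)$ \cite{Viro}. The boundary is acyclic for $L^2$, since $\Delta_{K_0}(\omega)\neq0$. On $-(B^4,F)$ the $L^2$ part therefore has complex index $-g+\frac12\sigma_{K_0}(\omega)$ \cite{APS}.

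Now close up $X_T$ with $-(B^4,F)$. By (A1) the total index on the closed orbifold is $-1-2g$, so its $L^2$ part has complex index $-g$. Indices add across an acyclic cross-section. Thus the complex index on $X_T$ is $-\frac12\sigma_{K_0}(\omega)=1$, and $\mathcal M$ has expected dimension one.

\emph{Step 3: $\mathcal M$ is not compact.} Near $A_0$, the space $\mathcal M$ is the quotient by $U(1)$ of the zero set of an equivariant map $\C^{h+1}\to\C^h$, with $U(1)$ acting with weight two. Suppose that $\mathcal M$ is compact. As in \cite{Don83} and \cite[Chapter 4]{FU}, a small equivariant finite rank perturbation near $A_0$ makes this map a submersion at the origin. A neighborhood of $A_0$ is then the ray $\C/U(1)$. Further small finite rank perturbations, supported in finitely many charts of irreducible connections, make the rest of the zero set regular and keep it compact. We obtain a compact $1$-manifold with a single boundary point, which is impossible.

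By (A2) and (A3), some sequence in $\mathcal M$ loses energy along the end. Its limit is an ASD connection $A_T$ on $X_T$ with $\kappa(A_T)<\kappa_0$.

\emph{Step 4: stretching the necks.} Let $Y$ be a slice in a neck or in the end, and let $X'$ be the compact part of $X_T$ that it bounds. For any connection $A$ on our bundle,
\begin{equation}\label{stokes}
\kappa(A|_{X'})+\cs(A|_Y)\equiv\kappa_0\pmod{1/N}.
\end{equation}
To see this, extend $A|_{X'}$ over a collar so that it ends at $\Theta$. Its Chern--Weil integral is then that of an abelian connection on $L\oplus L^{-1}$ which is flat on the boundary. This is $r/N^2$, because the annuli are null-homologous.

The energy of $A_T$ on unit segments far down the end tends to zero. By (A2), a sequence of slices converges to some $\rho_0\in R_N(K_0)$. By (\ref{stokes}), the number $e_0=\kappa_0-\kappa(A_T)\in(0,\kappa_0]$ is congruent to $\cs(\rho_0)$. There are finitely many such numbers, so we may let $T\to\infty$ through integers for which $e_0$ is constant.

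The $i$-th neck contains a unit segment on which $A_T$ has energy at most $\kappa_0/T$. Pass to a subsequence for which the restriction of $A_T$ to the middle slice of this segment converges to some $\rho_i\in R_N(K_i)$. We may also assume that the energy enclosed by this slice converges, and we write the limit as $\kappa_0-e_i$. Then $e_i\equiv\cs(\rho_i)$ by (\ref{stokes}). The enclosed regions are nested, so
$$0\leq\kappa_0-e_s\leq\dots\leq\kappa_0-e_1\leq\kappa_0-e_0.$$
This is the required chain.
\end{proof}

\section{Flat connections and reducible surgery}

Let $\mu,\lambda$ be the meridian and longitude of $K$, and let $E(K)$ be its exterior. Place $K_{p,q}$ on the boundary of a tubular neighborhood $V$ of $K$. Then $E(K_{p,q})$ is the union of $E(K)$ and $V$ along an annulus with core $h=\mu^q\lambda^p$. If $x$ is the core of $V$, van Kampen's theorem gives
$$\pi_1E(K_{p,q})=\langle\,\pi_1E(K),\,x\mid x^p=h\,\rangle.$$
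The curve $h$ is the slope $pq$ of the cable, and filling along it gives
\begin{equation}\label{redeq}
S^3_{pq}(K_{p,q})\cong S^3_{q/p}(K)\,\#\,L(p,q),
\end{equation}
where $x$ generates the fundamental group of the lens space \cite{Gordon}, \cite[Section 3]{Wu}.

As in \cite[Lemma 4.1]{Wu}, we need to know how the dual knot of this surgery passes through the two summands. Choose $p',q'$ with $pq'-qp'=1$. The curve $y=\mu^{q'}\lambda^{p'}$ on $\partial V$ crosses the cable once. Its push-offs into $V$ and into $E(K)$ therefore differ by a meridian of the cable. With a suitable orientation, this meridian is
\begin{equation}\label{dual}
\mu'=x^{p'}y^{-1}.
\end{equation}

The \emph{pattern space} of a satellite is the part of its exterior that lies outside $E(K)$. For a cable, its group is generated by $\mu$, $\lambda$ and $x$. A representation that is nonabelian on this group sends $h$ to $\pm1$, a dichotomy also used in \cite{NZ}. The next lemma shows that a small meridian leaves no room for holonomy in the lens space.

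\begin{lem}\label{cable}
Suppose that every $SU(2)$ representation $\rho$ of $\pi_1E(K)$ satisfies
\begin{equation}\label{slope}
\angle\rho(\lambda)\leq4m\,\angle\rho(\mu),
\end{equation}
and let $N>2p(|q|+4pm)$. Then every $\rho\in R_N(K_{p,q})$ is abelian on the pattern space.
\end{lem}

\begin{proof}
If $\rho(h)\neq\pm1$, then the images of $\mu$, $\lambda$ and $x$ all lie in its centralizer, which is a circle. So assume that $\rho(h)=\pm1$.

The element $\mu$ is a product of $p$ conjugates of meridians of the cable. After conjugation, we may therefore write $\rho(\mu)=e^{t\qi}$ and $\rho(\lambda)=e^{t'\qi}$ with $|t|\leq2\pi p/N$ and $|t'|\leq4m|t|$. The number $qt+pt'$ is a multiple of $\pi$, and our assumption on $N$ gives $|qt+pt'|<\pi$. Hence $qt+pt'=0$, and $\rho$ descends to the reducible manifold (\ref{redeq}).

On the first summand, $q't+p't'=t/p$, so $\angle\rho(y)\leq2\pi/N$. By (\ref{dual}), the holonomy on the second summand satisfies
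$$\angle\rho(x^{p'})\leq4\pi/N<2\pi/p.$$
Since $\rho(x)^p=1$, this forces $\rho(x^{p'})=1$. As $p'$ is prime to $p$, we get $\rho(x)=1$. The image of the pattern group is thus generated by the commuting elements $\rho(\mu)$ and $\rho(\lambda)$.
\end{proof}

For any pattern of winding number $p$, the first homology of the pattern space is freely generated by $\lambda$ and the meridian $\mu'$ of the satellite, and $[\mu]=p[\mu']$. Suppose that $N>2p$. Then restriction identifies the elements of $R_N(P(K))$ that are abelian on the pattern space with the classes of representations of $\pi_1E(K)$ such that
$$\angle\rho(\mu)=\theta:=\frac{2\pi p}{N}.$$

\section{Chern--Simons invariants of double twist knots}

Write $[g,h]=ghg^{-1}h^{-1}$. The Wirtinger presentation of the Borromean rings reduces to three meridians $a,b,c$, with respective longitudes
$$[c^{-1},b],\qquad[a^{-1},c],\qquad[b^{-1},a].$$
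The relations say that each meridian commutes with its longitude, and the first relation follows from the other two. The knot $D_{m,n}$ is the first component after surgeries $1/m$ and $1/n$, of the same sign, on the other two. Its group, which is also the group of its mirror image, is
\begin{equation}\label{group}
\langle\, a,b,c\mid b=[a^{-1},c]^m,\ c=[b^{-1},a]^n\,\rangle.
\end{equation}
In any representation, $\angle[a^{-1},c]\leq2\angle a$. Hence $\angle b\leq2m\angle a$ and $\angle[c^{-1},b]\leq4m\angle a$. So $D_{m,n}$ satisfies (\ref{slope}) for every $n$.

For the rest of this section we assume that
\begin{equation}\label{range}
0<m\theta\leq\frac\pi8,\qquad mn\theta^2\geq\frac{\pi^2}8.
\end{equation}
Then $\sin^2\theta\geq0.9\,\theta^2$, so $4mn\sin^2\theta>1$. The Seifert matrix now gives
\begin{equation}\label{signature}
\Delta_{D_{m,n}}(e^{2i\theta})=1-4mn\sin^2\theta\neq0,\qquad\sigma_{D_{m,n}}(e^{2i\theta})=-2.
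\end{equation}

We describe the representations by one real parameter $\delta$. The formulas are relatives of the trigonometric identities for Borromean cone-manifolds in \cite{Med}. Define $\zeta,\xi\in(-\frac\pi2,\frac\pi2)$ and $\alpha,\beta,\chi$ by
$$\sin\zeta=\sin\theta\sin\delta,\qquad\alpha=\frac{\cos\theta}{\cos\zeta},\qquad\beta=\frac{\sin\theta\cos\delta}{\cos\zeta},$$
$$\chi=2m\zeta,\qquad\sin\xi=\beta\sin\chi.$$
Note that $\alpha^2+\beta^2=1$ and $|\chi|\leq\pi/4$. Let $\varphi$ be the continuous branch of
\begin{equation}\label{phi}
\varphi=\arg(\cos\delta\cos\chi+i\sin\delta\cos\xi)
\end{equation}
that vanishes at $\delta=0$. Both $\varphi$ and $\xi$ are odd functions of $\delta$. The function $\xi$ has period $\pi$, and $\varphi(\delta+\pi)=\varphi(\delta)+\pi$. Using the unit vector $w=(\beta\cos\chi\,\qi+\alpha\qk)/\cos\xi$, define $\rho_\delta$ by
\begin{equation}\label{family}
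a=\alpha e^{-\zeta\qi}+\beta e^{(\chi+\zeta)\qi}\qj,\qquad b=e^{\chi\qi},\qquad c=e^{-\varphi w}.
\end{equation}
Then $\angle a=\theta$, and $\rho_0$ is abelian with $b=c=1$.

\begin{lem}\label{reps}
For every $\delta$, the elements {\rm(\ref{family})} satisfy $b=[a^{-1},c]^m$ and $[b^{-1},a]=e^{-2\xi w}$. Every nonabelian representation of {\rm(\ref{group})} with $\angle a=\theta$ is conjugate to $\rho_\delta$ for some $\delta\in(0,\frac\pi2)+\pi\Z_{\geq0}$ that solves
\begin{equation}\label{closing}
\varphi(\delta)=2n\,\xi(\delta).
\end{equation}
\end{lem}

\begin{proof}
Put $W=w\cos\xi$. Multiplying out gives
$$[b^{-1},a]=1-2\beta^2\sin^2\chi-2\beta\sin\chi\,W=e^{-2\xi w}.$$
Next put $a'=ae^{2\zeta\qi}$, $R=\beta\cos\zeta\cos\chi$ and $Q=\alpha\qi+\beta\sin\chi\,\qj-\beta\cos\chi\,\qk$. Then
$$a'-a=2\sin\zeta\,Q,\qquad a'W-Wa=2RQ.$$
By (\ref{phi}), $c$ is a positive multiple of $R-\sin\zeta\,W$, so these two identities give $a'c=ca$. Hence $[a^{-1},c]=e^{2\zeta\qi}$, whose $m$-th power is $b$.

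Conversely, consider a nonabelian representation with $\angle a=\theta$. Then $[a^{-1},c]\ne1$, since otherwise (\ref{group}) gives $b=c=1$. After conjugation, $[a^{-1},c]=e^{2\zeta\qi}$ with $0<\zeta\leq\theta$. This value of $\zeta$ determines some $\delta\in(0,\frac\pi2]$.

Write $a=A+B\qj$ with $A,B\in\R+\R\qi$. Since $ae^{2\zeta\qi}=cac^{-1}$ has the same real part as $a$, the product $Ae^{\zeta\qi}$ is real. Therefore $A=\alpha e^{-\zeta\qi}$ and $|B|=\beta$. A further conjugation by an element $e^{t\qi}$ puts $a$ and $b$ in the form (\ref{family}). The second relation in (\ref{group}) then gives $c=e^{-2n\xi w}$.

Both $c$ and $e^{-\varphi w}$ conjugate $a$ to $a'\neq a$. In particular $a$ does not commute with $w$, while it does commute with $e^{(\varphi-2n\xi)w}$. It follows that $\varphi+j\pi=2n\xi$ for an integer $j$. We have $\xi\geq0$ and $0<\varphi\leq\frac\pi2$, so $j\geq0$. The case $\delta=\frac\pi2$ cannot occur, since there $\xi=0$ and $\varphi=\frac\pi2$. Finally, replacing $\delta$ by $\delta+\pi$ conjugates (\ref{family}) by $\qk$ and changes the sign of $c$. So our representation is conjugate to $\rho_{\delta+j\pi}$, and $\delta+j\pi$ solves (\ref{closing}).
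\end{proof}

The Chern--Simons invariants will be expressed through the functions
$$F(\delta)=\int_0^\delta\xi\,d\varphi,\qquad f(\delta)=F(\delta)-\frac{\varphi(\delta)^2}{4n}.$$
We will also need the estimate
\begin{equation}\label{xibound}
|\xi|<1.05\,m\theta^2.
\end{equation}
It holds because $|\sin\chi|\leq2m|\sin\zeta|$, which gives $|\sin\xi|\leq m\sin\theta\tan\theta\leq1.03\,m\theta^2<0.16$.

\begin{lem}\label{values}
Let $\delta\in(0,\frac\pi2)+\pi\Z_{\geq0}$ solve {\rm(\ref{closing})}. Then
$$\begin{array}{ll}
m\theta^2-\dfrac{\pi^2}{8n}<f(\delta)\leq m\theta^2&\text{if }\delta<\dfrac\pi2,\\[10pt]
-\dfrac65\,nm^2\theta^4<f(\delta)<m\theta^2-\dfrac{\pi^2}{4n}&\text{if }\delta>\pi.
\end{array}$$
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{Fbound}
m\zeta(\delta)^2\leq F(\delta)\leq m\theta^2\qquad\text{for }0\leq\delta\leq\tfrac\pi2.
\end{equation}
For the moment, treat $\chi$ as an independent variable, so that $\xi$ and $\varphi$ are smooth functions on the rectangle $0\leq\delta\leq\frac\pi2$, $0\leq\chi\leq\frac\pi4$. The identity
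$$\tan\varphi=\tan\delta\,\sqrt{1+\alpha^2\tan^2\chi}$$
shows that $\varphi$ is nondecreasing in each variable.

In the interior of the rectangle, $(\zeta,\xi)$ are coordinates. The quantity $R=\beta\cos\zeta\cos\chi$ satisfies $R^2=\cos^2\zeta\cos^2\xi-\cos^2\theta$, and
$$\chi=\arg(R+i\cos\zeta\sin\xi),\qquad\varphi=\arg(R+i\sin\zeta\cos\xi).$$
Thus exchanging $\zeta$ and $\xi$ exchanges $\chi$ and $\varphi$. Differentiating $\sin\xi=\beta\sin\chi$ gives $\partial\chi/\partial\xi=\cos\zeta\cos\xi/R$, and by symmetry this equals $\partial\varphi/\partial\zeta$. Hence the form $\xi\,d\varphi-\chi\,d\zeta$ is closed.

This form vanishes on the edge $\chi=0$. Compare the path $\chi=2m\zeta$ with the path that follows this edge and then moves at constant $\delta$. We find
$$F(\delta)-m\zeta^2=\int_0^{2m\zeta}\xi\,\frac{\partial\varphi}{\partial\chi}\,d\chi\ \geq\ 0.$$
At $\delta=\frac\pi2$ the integrand vanishes, so $F(\frac\pi2)=m\theta^2$. Since $F$ is nondecreasing on $[0,\frac\pi2]$, this proves (\ref{Fbound}).

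Now return to $\chi=2m\zeta$. The function $\xi\,d\varphi/d\delta$ is odd and has period $\pi$, so $F$ has period $\pi$. If $\delta>\pi$, then $0\leq F(\delta)\leq m\theta^2$ and $\varphi>\pi$, which gives the upper bound for $f$. The lower bound follows from $\varphi^2/4n=n\xi^2$ and (\ref{xibound}).

Suppose that $\delta<\frac\pi2$. The upper bound follows from (\ref{Fbound}). Since $\cos\xi\geq\cos\chi$, formula (\ref{phi}) gives $\sin\varphi\leq\sin\delta/\cos\chi$. Using (\ref{closing}), we get
$$\sin\theta\cos\delta\sin\chi\leq\sin\xi\leq\frac{\varphi}{2n}\leq\frac{\pi\sin\varphi}{4n}\leq\frac{\pi\sin\delta}{4n\cos\chi}.$$
On the other hand, $\sin\chi\cos\chi\geq2\chi/\pi\geq(4m/\pi)\sin\theta\sin\delta$. Therefore
$$\cos\delta\leq\frac{\pi^2}{16\,mn\sin^2\theta}.$$
For $0\leq t\leq\frac\pi8$ we have $\sin2t\geq1.8\,t$. Integrating from $\zeta$ to $\theta$ gives
$$0.9\,(\theta^2-\zeta^2)\leq\sin^2\theta-\sin^2\zeta=\sin^2\theta\cos^2\delta.$$
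Since $mn\sin^2\theta\geq0.9\,\pi^2/8$, we conclude that
$$m(\theta^2-\zeta^2)\leq\frac{\pi^2}{16n}\cdot\frac{\pi^2}{14.4\,mn\sin^2\theta}<\frac{\pi^2}{16n}.$$
Also $\varphi^2/4n<\pi^2/16n$. These two estimates and (\ref{Fbound}) give the lower bound.
\end{proof}

The following computation is the method of Kirk and Klassen \cite{KK}. The answer depends on the pattern only through $\theta$.

\begin{lem}\label{csformula}
Let $P$ be a pattern of winding number $p\geq1$, and suppose that $\theta=2\pi p/N$ satisfies {\rm(\ref{range})}. Let $\rho\in R_N(P(D_{m,n}))$ be abelian on the pattern space and restrict to $\rho_\delta$, where $\delta>0$ solves {\rm(\ref{closing})}. Then
$$\cs(\rho)\equiv f(\delta)/\pi^2\pmod{1/N}.$$
\end{lem}

\begin{proof}
Let $V'\subset E(D_{m,n})$ be the solid torus of the $1/n$ surgery. By Lemma \ref{reps}, each $\rho_t$ with $0\leq t\leq\delta$ is a representation of $\pi_1(E(D_{m,n})-V')$ with $\angle a=\theta$. Extend it over the pattern space as an abelian representation whose meridian has angle $2\pi/N$. This gives a smooth path of flat orbifold connections on the complement of $V'$, running from $\Theta$ to $\rho$.

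The meridian of $V'$ is $c\,[b^{-1},a]^{-n}$, and $[b^{-1},a]$ is a longitude. Conjugate the path smoothly so that $w=-\qi$. The holonomies around these two curves become $e^{2\pi A(t)\qi}$ and $e^{2\pi B(t)\qi}$, where
$$2\pi A=\varphi-2n\xi,\qquad2\pi B=2\xi,\qquad A(0)=A(\delta)=0.$$
Let $x,y\in\R/2\pi\Z$ be the corresponding angular coordinates on $V'$. Let $\psi$ be a radial function equal to $0$ near the core and to $1$ near the boundary. Extend the path over $V'$ by the abelian connections $-(\psi A\,dx+B\,dy)\,\qi$, which are flat at $t=0$ and $t=\delta$.

We now have a connection over $[0,\delta]\times(S^3,P(D_{m,n}))$. Outside $V'$ it is flat on each slice, so its Chern--Weil form vanishes there. Inside $V'$ the Chern--Weil integral is $\pm2\int A\,dB=\mp2\int B\,dA$. Hence
$$\cs(\rho)\equiv\frac{\epsilon}{\pi^2}\int_0^\delta\xi\,d(\varphi-2n\xi)=\frac{\epsilon}{\pi^2}\big(F(\delta)-n\xi(\delta)^2\big)=\frac{\epsilon f(\delta)}{\pi^2}.$$
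The sign $\epsilon$ records only orientation conventions, and is independent of $m,n,N$ and $P$.

To determine $\epsilon$, consider the knot $D_{1,8}$ itself, with $N=16$ and $\theta=\pi/8$. By (\ref{xibound}) we have $2n\xi<\pi$, so (\ref{closing}) has no solution with $\delta>\pi$. Lemmas \ref{reps} and \ref{values} then give $0<f/\pi^2\leq1/64$ for every nonabelian representation. This knot is unknotted by changing one positive crossing, so it is $4$-slice. By (\ref{signature}) and Proposition \ref{chain} with $s=0$, some Chern--Simons invariant lies in $(0,1/64]$ modulo $1/16$. This is impossible if $\epsilon=-1$, so $\epsilon=1$.
\end{proof}

As a check on the constants, note that the upper limit $m\theta^2/\pi^2$ for these values equals $4p^2m/N^2$. This is exactly the energy of the reducible connection associated with a disk having $p^2m$ positive double points.

\section{Proof of the clasp number formula}

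For large $n$, the second range in Lemma \ref{values} contains small positive numbers, so a single knot does not give a sharp bound. We get around this by starting with a value of $n$ for which the second range is negative, and then doubling $n$ repeatedly.

\begin{lem}\label{doubling}
Let $P$ be a pattern of winding number $p\geq1$. Put $M=p^2m$, let $J=2^s$ with $s\geq0$, and let $N$ be a positive multiple of $16JM$. Assume the following, where $\omega=e^{4\pi i/N}$.
\begin{itemize}
\item[{\rm(i)}] $\Delta_{P(U)}(\omega)\neq0$ and $\sigma_{P(U)}(\omega)=0$.
\item[{\rm(ii)}] For every $n$, each element of $R_N(P(D_{m,n}))$ is abelian on the pattern space.
\end{itemize}
Then
$$c^+(P(D_{m,n}))>M\Big(1-\frac1{2J}\Big)\qquad\text{for all }n\geq\frac{JN^2}{16M}.$$
\end{lem}

\begin{proof}
Suppose that the inequality fails for some such $n$, and let $r=4c^+(P(D_{m,n}))$. Then $r<4M<N$. For $0\leq i\leq s$, put
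$$n_i=\frac{2^iN^2}{16M},\qquad K_i=P(D_{m,n_i}).$$
One removes a full twist from a band of $D_{m,n}$ by changing a positive crossing. By (a), (b) and (c) of Section 2, $K_s$ is $r$-slice and $K_s\succeq\dots\succeq K_0$.

With $\theta=2\pi p/N$, we have $m\theta\leq\pi/8$ and $mn_i\theta^2=2^i\pi^2/4$. So (\ref{range}) holds for every $n_i$. By (d), (i) and (\ref{signature}), $\Delta_{K_0}(\omega)\neq0$ and $\sigma_{K_0}(\omega)=-2$. Proposition \ref{chain} therefore provides $\rho_i\in R_N(K_i)$ and numbers $e_i\equiv\cs(\rho_i)$ with
\begin{equation}\label{ebound}
0<e_0\leq\dots\leq e_s\leq\frac r{N^2}\leq H\Big(1-\frac1{2J}\Big),\qquad\text{where }H=\frac{4M}{N^2}.
\end{equation}

Since $0<e_i<1/N$, no $\rho_i$ is abelian. By (ii), its restriction to the companion is nonabelian and has meridian angle $\theta$. Observe that $H=m\theta^2/\pi^2=1/4n_0$ and $\frac65\cdot\frac{\pi^2}4<3$. Lemmas \ref{reps}, \ref{values} and \ref{csformula} show that $e_i$ is congruent modulo $1/N$ to a number in one of the intervals
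$$I_i=\big(H(1-2^{-i-1}),\,H\big],\qquad I_i'=\big(-3JH,\,H(1-2^{-i})\big).$$
Both intervals, and $e_i$ itself, lie in $(-3JH,H]$. This half-open interval has length at most $4JH\leq1/N$, so the congruence is an equality. Thus $e_i\in I_i\cup I_i'$.

The interval $I_0'$ consists of negative numbers, so $e_0\in I_0$. If $e_{i-1}\in I_{i-1}$, then $e_i\geq e_{i-1}>H(1-2^{-i})$, which forces $e_i\in I_i$. By induction, $e_s>H(1-\frac1{2J})$. This contradicts (\ref{ebound}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M=p^2m$, let $J$ be any power of two, and take $N=16JM$. Since $|q|\leq3pm$, we have
$$2p(|q|+4pm)\leq14M<N.$$
So Lemma \ref{cable} gives hypothesis (ii) of Lemma \ref{doubling}. The roots of the Alexander polynomial of $T_{p,q}$ are $|pq|$-th roots of unity other than $1$, and $2|pq|<N$. Hence there is no root on the arc from $1$ to $\omega$, which gives hypothesis (i). We conclude that
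\begin{equation}\label{quant}
c^+(K_{p,q})>M\Big(1-\frac1{2J}\Big)\qquad\text{for }n\geq16J^3M.
\end{equation}
Choose $J$ with $M/2<J\leq M$. For $n\geq16M^4$ this yields $c^+(K_{p,q})>M-1$, and hence $c^+(K_{p,q})\geq M$.

For the reverse inequality, unknot $K$ by changing $m$ positive crossings in the band with $m$ twists. Each change induces $p^2$ changes of positive crossings in the cable, and lowers the cabling framing by $2$. After $M$ crossing changes, $K_{p,q}$ has become the torus knot $T_{p,q-2pm}$. Since $q-2pm\leq1$, this is an unknot or a negative torus knot. It can be unknotted by changing only negative crossings, so its positive clasp number is zero. Thus $c^+(K_{p,q})\leq M$ by (b). When $q=2pm\pm1$, the torus knot is already trivial, and $M\leq c(K_{p,q})\leq u(K_{p,q})\leq M$.
\end{proof}

Our method does not determine $u(D_{m,n})$ exactly when $m$ and $n$ are large and comparable. It does give the linear bound in Corollary \ref{genusone}.

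\begin{proof}[Proof of Corollary \ref{genusone}]
The first statement is Theorem \ref{main} with $p=1$. For the second, the upper bound $u(D_{m,n})\leq m$ was observed above. Put $m'=\lfloor m/16\rfloor$. If $m'=0$, it is enough to note that $D_{m,n}$ has nonzero signature and so is not slice. Otherwise $n\geq16m'$, and (b) together with (\ref{quant}) for $p=J=1$ gives
$$c^+(D_{m,n})\geq c^+(D_{m',n})>m'/2.$$
Since $c^+$ is an integer, $c^+(D_{m,n})\geq(m'+1)/2>m/32$.
\end{proof}

The reducible surgery is what makes the range of $n$ explicit for cables. For other patterns the lower bound persists, without an explicit range.

\begin{prop}\label{general}
Let $P$ be any pattern of winding number $p$, and let $m\geq1$. For all sufficiently large $n$,
$$u(P(D_{m,n}))\geq c^+(P(D_{m,n}))\geq p^2m.$$
\end{prop}

\begin{proof}
We may assume that $p\geq1$. Fix a power of two $J\geq p^2m$. By Lemma \ref{doubling}, it suffices to verify (i) and (ii) for all large $N$. Hypothesis (i) holds because $\omega\to1$.

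The pattern space is the exterior of a two-component link of linking number $p$, with meridians $\mu'$ and $\lambda$. Let $\rho\in R_N(P(D_{m,n}))$. The element $\mu$ is a product of a fixed number of conjugates of $\mu'^{\pm1}$. By (\ref{slope}), $\angle\rho(\lambda)=O(1/N)$, uniformly in $n$. So the images $x_i$ of the Wirtinger generators of the link satisfy $|x_i-1|=O(1/N)$. Here and below, constants depend only on $P$ and $m$.

Put $\eta=\max|x_ix_j-x_jx_i|$, $x=\rho(\mu')$ and $y=\rho(\lambda)$. The images of two fixed homologous words differ by $O(\eta)$, since their quotient is a product of conjugates of commutators of generators. Thus each $x_i$ is within $O(\eta)$ of $x$ or $y$. Using $|gh-hg|\leq2|g|\,|h-1|$, we get
$$\eta\leq|xy-yx|+O(\eta/N).$$
The longitude of $P$ commutes with $\mu'$, and its image is within $O(\eta)$ of $y^p$. Hence $|xy^p-y^px|=O(\eta/N)$. For large $N$, the imaginary part of $y^p$ is at least half that of $y$ and is parallel to it, so $|xy-yx|=O(\eta/N)$ as well. Altogether $\eta=O(\eta/N)$. For large $N$ this forces $\eta=0$, which is (ii).
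\end{proof}

\begin{thebibliography}{99}

\bibitem{APS} M. Atiyah, V. Patodi and I. Singer, \emph{Spectral asymmetry and Riemannian geometry II}, Math. Proc. Cambridge Philos. Soc. 78 (1975).

\bibitem{CZZ} D. Chen, I. Zemke and H. Zhou, \emph{Unknotting number and L-space satellite operations}, arXiv:2609.14520.

\bibitem{CS} O. Collin and B. Steer, \emph{Instanton Floer homology for knots via 3-orbifolds}, J. Differential Geom. 51 (1999).

\bibitem{Daemi} A. Daemi, \emph{Chern--Simons functional and the homology cobordism group}, Duke Math. J. 169 (2020).

\bibitem{DS} A. Daemi and C. Scaduto, \emph{Chern--Simons functional, singular instantons, and the 4-dimensional clasp number}, J. Eur. Math. Soc. 26 (2024).

\bibitem{Don83} S. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. 18 (1983).

\bibitem{Don} S. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.

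\bibitem{Ech} M. Echeverria, \emph{A generalization of the Tristram--Levine knot signatures as a singular Furuta--Ohta invariant for tori}, arXiv:1908.11359.

\bibitem{FP} P. Feller and J. Park, \emph{A note on the four-dimensional clasp number of knots}, Math. Proc. Cambridge Philos. Soc. 173 (2022).

\bibitem{FS} R. Fintushel and R. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. 122 (1985).

\bibitem{FU} D. Freed and K. Uhlenbeck, \emph{Instantons and four-manifolds}, Springer, 1984.

\bibitem{Furuta} M. Furuta, \emph{Homology cobordism group of homology 3-spheres}, Invent. Math. 100 (1990).

\bibitem{Gordon} C. Gordon, \emph{Dehn surgery and satellite knots}, Trans. Amer. Math. Soc. 275 (1983).

\bibitem{HLP} J. Hom, T. Lidman and J. Park, \emph{Unknotting number and cabling}, arXiv:2206.04196.

\bibitem{Imori} H. Imori, \emph{Instanton knot invariants with rational holonomy parameters and an application for torus knot groups}, arXiv:2108.13998.

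\bibitem{IPT} H. Imori, J. Park and M. Taniguchi, \emph{Unknotting number, ribbon concordance, and singular instantons}, arXiv:2607.12768.

\bibitem{JZ} A. Juh\'asz and I. Zemke, \emph{New Heegaard Floer slice genus and clasp number bounds}, arXiv:2007.07106.

\bibitem{KK} P. Kirk and E. Klassen, \emph{Chern--Simons invariants of 3-manifolds and representation spaces of knot groups}, Math. Ann. 287 (1990).

\bibitem{KM} P. Kronheimer and T. Mrowka, \emph{Gauge theory for embedded surfaces I}, Topology 32 (1993).

\bibitem{KMconc} P. Kronheimer and T. Mrowka, \emph{Instantons and some concordance invariants of knots}, J. London Math. Soc. 104 (2021).

\bibitem{Lith} R. Litherland, \emph{Signatures of iterated torus knots}, Lecture Notes in Math. 722, Springer, 1979.

\bibitem{Med} A. Mednykh, \emph{On hyperbolic and spherical volumes for knot and link cone-manifolds}, in Kleinian groups and hyperbolic 3-manifolds, London Math. Soc. Lecture Note Ser. 299, 2003.

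\bibitem{NZ} Y. Ni and X. Zhang, \emph{Detection of knots and a cabling formula for A-polynomials}, Algebr. Geom. Topol. 17 (2017).

\bibitem{NST} Y. Nozaki, K. Sato and M. Taniguchi, \emph{Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. 26 (2024).

\bibitem{Owens} B. Owens, \emph{Unknotting information from Heegaard Floer homology}, Adv. Math. 217 (2008).

\bibitem{Viro} O. Viro, \emph{Branched coverings of manifolds with boundary, and invariants of links I}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

\bibitem{Wu} Z. Wu, \emph{A cabling formula for $\nu^+$ invariant}, arXiv:1501.04749.

\end{thebibliography}

\end{document}
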